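\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\vi}{\vskip 0.1in \noindent}

\begin{document}
\title{Helly groups are exact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyperbolic groups, cocompactly cubulated groups, Garside groups and mapping class groups all act properly and coboundedly on injective metric spaces. We prove that every group with such an action is exact. In particular, Helly groups are exact. More generally, a graph of bounded vertex degrees has Property A if it embeds quasi-isometrically into an injective space that does not contain unit cubes of arbitrarily large dimension. Following Elek's work on uniform hyperfiniteness, we reduce Property A to a statement about a single weight on the edges. The weight defines a reversible random walk, and we show that in such an injective space these walks have uniformly sublinear speed. As a complement, we prove that systolic groups are exact.
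\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent
We begin with the two notions that this paper connects, Property A and injectivity.
\vi
Let $G$ be a connected graph of bounded vertex degrees, with shortest path metric $d_G$ and balls $B_R(x,G)$. We write $\cK_R$ for the set of all maps $p:V(G)\to\Prob(V(G))$ such that each $p(x)$ is supported in $B_R(x,G)$. The graph $G$ has \textbf{Property A} \cite{Yu,HR} if for every $\eps>0$ one can find $R\geq1$ and $p\in\cK_R$ such that
$$\|p(x)-p(y)\|_1\leq\eps\quad\text{for all edges }xy.$$
This property passes to coarsely embedded spaces. A finitely generated group is \textbf{exact} if and only if its Cayley graph has Property A \cite{Ozawa}.
\vi
A metric space $(Z,d)$ is \textbf{injective} if every family of closed balls $B(a_i,r_i)$ satisfying $d(a_i,a_j)\leq r_i+r_j$ for all $i,j$ has a common point (see \cite{Lang}). A connected graph is \textbf{Helly} if every family of pairwise intersecting balls has a common vertex. A group is called
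\begin{itemize}
\item \textbf{Helly}, if it acts properly and cocompactly on a locally finite Helly graph,
\item \textbf{coarsely injective}, if it acts metrically properly and coboundedly by isometries on an injective space.
\end{itemize}
Helly groups are coarsely injective. They include hyperbolic groups, cocompactly cubulated groups and finitely presented graphical $C(4)$--$T(4)$ small cancellation groups \cite{CCGHO}. They also include weak Garside groups of finite type and Artin groups of type FC \cite{HuO}. Hierarchically hyperbolic groups, such as mapping class groups, are coarsely injective \cite{HHP}.
\vi
Chalopin, Chepoi, Genevois, Hirai and Osajda \cite{CCGHO} proved that Helly groups are biautomatic and satisfy the coarse Baum--Connes conjecture. Exactness is known for several of the subclasses above, in each case through some additional structure: hyperplanes \cite{CN,GN}, coarse medians \cite{SW} or a hierarchy \cite{BHS}. To our knowledge, it has been open whether all Helly groups are exact.
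\vi
The injective space $\ell_\infty$ contains every countable connected graph isometrically, so some bound on the dimension is needed. The following weak one is enough.

\begin{definition}
An injective space is \textbf{$D$-thin} if it contains no isometric copy of the cube $[0,1]^{D+1}$ with the supremum metric. It is \textbf{thin} if, after rescaling the metric, it is $D$-thin for some integer $D\geq0$.
\end{definition}
\noindent
Injective spaces of finite topological dimension are thin, and so are those of bounded geometry (Lemma \ref{bg}). Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a connected graph of bounded vertex degrees that embeds quasi-isometrically into a thin injective space. Then $G$ has Property A.
\end{theorem}

\begin{theorem}\label{groups}
Helly graphs of bounded vertex degrees have Property A. Coarsely injective groups, and in particular Helly groups, are exact.
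\end{theorem}
\noindent
The proof of Theorem \ref{main} is a chain of four implications, which occupy Sections \ref{s3}--\ref{s6}:
\begin{gather*}
\text{thinness}\ \Rightarrow\ \text{persistence}\ \Rightarrow\ \text{uniformly sublinear speed}\\
\Rightarrow\ \text{weighted amenability}\ \Rightarrow\ \text{Property A}.
\end{gather*}
The last implication is the idea we take from Elek \cite{Elek}. The first two contain the new work. Theorem \ref{groups} is deduced in Section \ref{s7}.
\vi
The other basic class of combinatorial nonpositive curvature consists of the systolic complexes \cite{JS}. Here Property A was proved in dimension two by Hoda and Osajda \cite{HoO}. Recently, Blufstein, Chepoi, Gui and Osajda \cite{BCGO} proved it for uniformly locally finite systolic complexes that are \emph{fit}, a restriction on the size of metric intervals. In Section \ref{s8} we remove this restriction by a short argument that is independent of the rest of the paper.

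\begin{theorem}\label{syst}
The $1$-skeleton of a uniformly locally finite systolic complex has Property A. In particular, systolic groups are exact.
\end{theorem}

\section{Further motivation and examples}
\noindent
Property A is usually proved by writing down the map $p$, for instance by averaging along geodesics that run towards a base point. We do not know how to do this in a general Helly graph. Elek \cite{Elek} showed how a requirement at every point of a measured graph can be traded, through the Hahn--Banach theorem, for a requirement on average with respect to an arbitrary weight. For countable graphs, such weighted conditions go back to \cite{BNSWW,Sako}.
\vi
The gain is that the solution may now depend on the weight. A finitely supported weight on the edges defines a stationary reversible random walk, and we take $p(x)$ to be the distribution of this walk, started at $x$, at a suitable time. This works if the walk is slow. Bounds on the speed of such walks are the subject of Ball's theory of Markov type \cite{Ball}, but we need only a very weak bound.
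\vi
Here is why the walk should be slow. Suppose that at some scale it has positive speed and its trajectories are almost geodesic. Say that a point $z$ is \emph{behind} a piece of trajectory if the piece moves away from $z$ at almost full speed. We show that a point behind one piece is usually behind the next piece too, with \emph{no loss} in the error term. Hence the distance to the farthest point behind usually increases along the walk. Reversibility says that it should decrease equally often. Local-to-global statements of this kind are reminiscent of the avalanche principle \cite{GS}. Two examples show the role of the hypotheses.
\vi
\textbf{Example 1.} Move along a long cycle, away from a vertex $z$. The distance to $z$ grows at full speed until we reach the antipode of $z$, and then it starts to fall. Every vertex is the antipode of some $z$. So at every step some point ceases to be behind us. This is the behaviour that thinness excludes. It does occur in regular graphs of large girth, where the simple random walk keeps a positive speed for a long time.
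\vi
\textbf{Example 2.}  Consider the deterministic tour that runs along a path of length $N$ and back again, started at a uniformly random time. It is a stationary Markov chain in a tree, the state being the position together with the direction. Its speed is close to $1$ at all scales much smaller than $N$. The distance to the farthest point behind increases almost always and collapses at the two turns. Thus stationarity alone is not enough.

\section{Thinness implies persistence}\label{s3}
\noindent
Fix an integer $Q\geq1$ and a real number $\eta\geq1$. Define thresholds
$$\tau_i=4^{Q-i}\eta,\qquad 0\leq i\leq Q.$$
For $0\leq i<Q$ we have
\begin{equation}\label{thr}
1+\sum_{l=i+1}^{Q}(\tau_l+1)\leq\tau_i .
\end{equation}
Indeed, with $m=Q-i\geq1$, the left hand side is at most $\eta\big(\frac{4^m-1}{3}+m+1\big)\leq4^m\eta$.
\vi
A \textbf{track} in a metric space $Z$ consists of points $p_0,\dots,p_{Q+1}$ and real numbers $0=\ell_0\leq\ell_1\leq\dots\leq\ell_{Q+1}$ such that
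$$d(p_i,p_j)\leq\ell_j-\ell_i\quad\text{whenever }i\leq j.$$
The \textbf{lag} of a point $z\in Z$ is the function
$$\lambda_z(i)=\ell_i+d(p_0,z)-d(p_i,z).$$
By the triangle inequality, $0=\lambda_z(0)\leq\lambda_z(1)\leq\dots\leq\lambda_z(Q+1)$.

\begin{definition}
An index $1\leq i\leq Q$ is \textbf{critical} for the track if $\ell_i\geq\tau_0$ and some $z\in Z$ satisfies
$$\lambda_z(i)\leq\tau_i\quad\text{and}\quad\lambda_z(i+1)-\lambda_z(i)>\tau_i.$$
\end{definition}
\noindent
By \textbf{persistence} we mean the conclusion of the next proposition. Its proof turns the critical indices into independent coordinates. The mechanism, a matching of points that is strictly longer than its competitors, is familiar from the work of Dress \cite{Dress} and of Descombes and Lang \cite{DL} on combinatorial dimension.

\begin{proposition}\label{persist}
In a $D$-thin injective space $Z$, every track has at most $D$ critical indices.
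\end{proposition}
\begin{proof}
Let $C$ be the set of critical indices. We embed $[0,1]^C$ isometrically into $Z$. For $i\in C$ choose a point $z_i$ as in the definition, and write $\lambda_i=\lambda_{z_i}$. Put $s_i=\sum_{l=1}^{i}(\tau_l+1)$. For $a\in[0,1]^C$ let $\sigma_i=s_i+a_i$. By \eqref{thr},
\begin{equation}\label{sig}
\lambda_i(i)\leq\tau_i\leq\sigma_i\leq\tau_0\leq\ell_j\qquad\text{for all }i,j\in C.
\end{equation}
Consider the family $\mathcal B(a)$ of balls
$$B\big(p_i,\ \ell_i-\sigma_i\big),\qquad B\big(z_i,\ d(p_0,z_i)+\sigma_i-\lambda_i(i)\big)\qquad(i\in C).$$
The radii are non-negative by \eqref{sig}. We check that for any two of these balls the sum of the radii is at least the distance between the centers.
\begin{itemize}
\item \emph{Centers $z_i$ and $z_j$.} By \eqref{sig}, both balls contain $p_0$.
\item \emph{Centers $p_i$ and $p_j$, where $i<j$.} By \eqref{sig}, $\sigma_i+\sigma_j\leq2\ell_i$. So the sum of the radii is at least $\ell_j-\ell_i\geq d(p_i,p_j)$.
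\item \emph{Centers $p_j$ and $z_i$.} Since $d(p_j,z_i)=\ell_j+d(p_0,z_i)-\lambda_i(j)$, we need
\begin{equation}\label{cross}
\sigma_j-\sigma_i\leq\lambda_i(j)-\lambda_i(i).
\end{equation}
If $j=i$, equality holds. If $j<i$, the left hand side is at most $s_j+1-s_i\leq-\tau_i$, and the right hand side is at least $-\lambda_i(i)\geq-\tau_i$. If $j>i$, the left hand side is at most $s_j+1-s_i\leq\tau_i$ by \eqref{thr}, and the right hand side is at least $\lambda_i(i+1)-\lambda_i(i)>\tau_i$.
\end{itemize}

Now well-order $[0,1]^C$. We choose points $v_a\in Z$ recursively so that $v_a$ lies in every ball of $\mathcal B(a)$, and in $B(v_b,\|a-b\|_\infty)$ for every $b$ preceding $a$. Injectivity allows this, for two reasons. First, if $b$ and $b'$ precede $a$, then
$$d(v_b,v_{b'})\leq\|b-b'\|_\infty\leq\|a-b\|_\infty+\|a-b'\|_\infty.$$
Second, $v_b$ lies in all balls of $\mathcal B(b)$, whose radii differ from the corresponding radii in $\mathcal B(a)$ by at most $\|a-b\|_\infty$.

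The map $a\mapsto v_a$ is $1$-Lipschitz by construction. The radii of the balls of $\mathcal B(a)$ around $p_i$ and $z_i$ add up to exactly $d(p_i,z_i)$. Therefore
$$d(v_a,p_i)=\ell_i-s_i-a_i .$$
It follows that $d(v_a,v_b)\geq|a_i-b_i|$ for every $i\in C$. So the map is an isometric embedding, and $|C|\leq D$.
\end{proof}

\section{Persistence implies uniformly sublinear speed}\label{s4}
\begin{definition}
A graph $G$ has \textbf{uniformly sublinear speed} if for every $\eps>0$ there are arbitrarily large integers $n$ with the following property. Every stationary reversible Markov chain $(W_t)$ on a finite subset of $V(G)$, with $d_G(W_0,W_1)\leq1$ almost surely, satisfies
$$\E\,d_G(W_0,W_n)\leq\eps n.$$
\end{definition}
\noindent
We first prove the corresponding estimate in the injective space.

\begin{proposition}\label{speed}
For all $D\geq0$, $L\geq1$ and $0<\delta<1$ there is an integer $n_0\geq1$ such that the following holds. Let $Z$ be a $D$-thin injective space and let $(W_t)$ be a stationary reversible Markov chain on a finite set $V$. Let $\phi:V\to Z$ satisfy $d(\phi(W_0),\phi(W_1))\leq L$ almost surely. Then for every positive multiple $n$ of $n_0$,
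$$\E\,d(\phi(W_0),\phi(W_n))\leq7\delta Ln.$$
\end{proposition}
\begin{proof}
Set
$$Q=\Big\lceil\frac{D+1}{\delta^2}\Big\rceil,\quad\theta=\frac{\delta}{4^{Q}},\quad J=\Big\lceil\frac{2^QL}{\delta\theta}\Big\rceil,\quad k_0=\Big\lceil\frac1\theta\Big\rceil,\quad n_0=k_02^{QJ}.$$
Let $v(k)=\frac1k\E\,d(\phi(W_0),\phi(W_k))\in[0,L]$. By stationarity and the triangle inequality, $v(mk)\leq v(k)$ for all $m,k\geq1$. So it suffices to find a divisor $k$ of $n_0$ with $v(k)\leq7\delta L$.
\vi
\textbf{Step 1. Choosing the scale.} The sequence $v(k_02^{Qj})$, $0\leq j\leq J$, is non-increasing. Hence for some $k=k_02^{Qj}$ with $j<J$,
\begin{equation}\label{plateau}
v(k)-v(2^Qk)\leq L/J\leq2^{-Q}\delta\theta .
\end{equation}
We use the thresholds of Section \ref{s3} with $\eta=\theta k\geq1$. Thus $\tau_0=\delta k$.

The chain $Y_t=W_{tk}$ is again stationary and reversible. Write $y_t=\phi(Y_t)$. We form a random track by setting $p_0=y_0$ and
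$$p_i=y_{2^{i-1}},\qquad\ell_i=\sum_{0\leq t<2^{i-1}}d(y_t,y_{t+1})\qquad(1\leq i\leq Q+1).$$
By Proposition \ref{persist}, this track always has at most $D$ critical indices. So we can fix a deterministic index $1\leq i\leq Q$ with
\begin{equation}\label{rare}
\P(i\text{ is critical})\leq D/Q\leq\delta^2 .
\end{equation}
Let $K=2^{i-1}$, so that $p_i=y_K$ and $p_{i+1}=y_{2K}$.
\vi
\textbf{Step 2. The farthest point behind.} For a sequence $b=(b_0,\dots,b_K)$ in $V$, put
$$\len(b)=\sum_{0\leq t<K}d(\phi(b_t),\phi(b_{t+1})).$$
We say that $z\in\phi(V)$ is \textbf{behind} $b$ if
$$\len(b)+d(\phi(b_0),z)-d(\phi(b_K),z)\leq\tau_i .$$
Let $M(b)$ be the maximum of $d(\phi(b_0),z)$ over all $z\in\phi(V)$ behind $b$, with $M(b)=-\infty$ if there is no such point. The maximum exists because $V$ is finite.

Consider the consecutive blocks $\beta=(Y_0,\dots,Y_K)$ and $\beta'=(Y_K,\dots,Y_{2K})$. Then $\len(\beta)=\ell_i$. A point $z\in\phi(V)$ is behind $\beta$ exactly when $\lambda_z(i)\leq\tau_i$. It is behind $\beta'$ exactly when $\lambda_z(i+1)-\lambda_z(i)\leq\tau_i$.

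We claim that
\begin{equation}\label{grow}
\len(\beta)\geq\tau_0,\quad M(\beta)>-\infty,\quad i\text{ not critical}\quad\Longrightarrow\quad M(\beta')>M(\beta).
\end{equation}
Indeed, let $z$ attain $M(\beta)$. As $i$ is not critical, $z$ is behind $\beta'$ as well. Therefore
$$M(\beta')\geq d(y_K,z)\geq d(y_0,z)+\len(\beta)-\tau_i>M(\beta),$$
where we used $\tau_0>\tau_i$.
\vi
\textbf{Step 3. A function of the state.} For a state $x$ of positive probability, let $q(x)\in[-\infty,\infty)$ be the least value such that
$$\P\big(M(\beta)\leq q(x)\mid Y_0=x\big)\geq\delta .$$
Consider the three events
\begin{align*}
E_1&=\{M(\beta)=-\infty\},\\
E_2&=\{M(\beta)<q(Y_0)\},\\
E_3&=\{\len(\beta)\geq\tau_0,\ M(\beta)>-\infty,\ q(Y_K)\leq M(\beta)\}.
\end{align*}
Each of them has probability at most $\delta$, as we now show.

On $E_1$ the point $y_0$ is not behind $\beta$. So $\lambda_{y_0}(Q+1)\geq\lambda_{y_0}(i)>\tau_i\geq\eta$. On the other hand, \eqref{plateau} gives
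$$\E\,\lambda_{y_0}(Q+1)=\E\,\ell_{Q+1}-\E\,d(y_0,y_{2^Q})=2^Qk\big(v(k)-v(2^Qk)\big)\leq\delta\eta .$$
Since lags are non-negative, Markov's inequality yields $\P(E_1)\leq\delta$.

The bound $\P(E_2)\leq\delta$ follows from the minimality of $q(x)$.

The event $E_3$ is determined by $\beta$. By the Markov property, given $\beta$, we have $M(\beta')\leq q(Y_K)$ with probability at least $\delta$. If this happens on $E_3$, then $M(\beta')\leq M(\beta)$, so $i$ is critical by \eqref{grow}. Hence $\delta\,\P(E_3)\leq\delta^2$ by \eqref{rare}.
\vi
\textbf{Step 4. Reversibility.} Outside $E_1\cup E_2\cup E_3$, the inequality $\len(\beta)\geq\tau_0$ implies $q(Y_K)>M(\beta)\geq q(Y_0)$. Thus
$$\P\big(\len(\beta)\geq\tau_0\text{ and }q(Y_K)\leq q(Y_0)\big)\leq3\delta .$$
Reversing $\beta$ preserves its distribution and its length, and it exchanges $Y_0$ and $Y_K$. So the same bound holds with $q(Y_0)\leq q(Y_K)$ in place of $q(Y_K)\leq q(Y_0)$. Adding the two bounds, we get $\P(\len(\beta)\geq\tau_0)\leq6\delta$. Finally, $\len(\beta)\leq KkL$ almost surely, whence
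$$Kk\,v(k)=\E\len(\beta)\leq\delta k+6\delta KkL .$$
This gives $v(k)\leq7\delta L$, as required.
\end{proof}

\begin{corollary}\label{cor1}
A connected graph that embeds quasi-isometrically into a thin injective space has uniformly sublinear speed.
\end{corollary}
\begin{proof}
Rescale the space so that it is $D$-thin. Let $\phi$ be the embedding, and choose $A\geq1$ such that
$$A^{-1}d_G(x,y)-A\leq d(\phi(x),\phi(y))\leq A\,d_G(x,y)+A .$$
Proposition \ref{speed} with $L=2A$ gives $\E\,d_G(W_0,W_n)\leq14\delta A^2n+A^2$ for all positive multiples $n$ of $n_0$. Choose $\delta$ small and then $n$ large.
\end{proof}

\section{Uniformly sublinear speed implies weighted amenability}\label{s5}
\noindent
The next notion is the analogue for maps in $\cK_R$ of the weighted hyperfiniteness of \cite{Elek}.

\begin{definition}
A graph $G$ is \textbf{$(\eps,R)$-weighted amenable} if for every finitely supported probability measure $c$ on its edges there is $p\in\cK_R$ such that
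$$\sum_{xy\in E(G)}c(xy)\,\|p(x)-p(y)\|_1\leq\eps .$$
It is \textbf{weighted amenable} if for every $\eps>0$ this holds for some $R$.
\end{definition}
\noindent
We pass from speed to amenability by the entropy method of Kaimanovich and Vershik \cite{KV}. This is the first place where the degree bound is needed.

\begin{proposition}\label{entropy}
A connected graph $G$ of bounded vertex degrees with uniformly sublinear speed is weighted amenable.
\end{proposition}
\begin{proof}
Let $\Delta\geq2$ bound the degrees. Fix $\alpha>0$, and take an integer $n$ that works for $\alpha$ in the definition of uniformly sublinear speed and satisfies $\log(n+1)\leq\alpha n$.

Let $c$ be given. Pick a random edge $e$ according to $c$, and let $W_0$ and $W_1$ be two independent uniformly random ends of $e$. The joint distribution of $(W_0,W_1)$ is symmetric. It therefore defines a stationary reversible Markov chain $(W_t)$ on a finite set $V\subset V(G)$, with steps of length at most $1$.

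Let $P_x^j$ be the distribution of $W_j$ given $W_0=x$, and let $H_j=H(W_j\mid W_0)$ be the conditional entropy. The distance $d_G(W_0,W_n)$ takes at most $n+1$ values, and a sphere of radius $r$ has at most $\Delta^r$ vertices. Hence
$$H_n\leq\log(n+1)+\log\Delta\cdot\E\,d_G(W_0,W_n)\leq\alpha n(1+\log\Delta).$$
As $H_0=0$, there is $0\leq j<n$ with $H_{j+1}-H_j\leq\alpha(1+\log\Delta)$. By the Markov property and stationarity,
$$H_{j+1}-H_j=H(W_{j+1}\mid W_0)-H(W_{j+1}\mid W_0,W_1)=\E\,\mathrm{KL}\big(P^j_{W_1}\,\big\|\,P^{j+1}_{W_0}\big),$$
where $\mathrm{KL}$ denotes relative entropy. The inequalities of Pinsker and Jensen now give
$$\E\,\big\|P^j_{W_1}-P^{j+1}_{W_0}\big\|_1\leq\sqrt{2\alpha(1+\log\Delta)} .$$
Given $e=xy$ and $W_0$, the vertex $W_1$ is uniform on $\{x,y\}$. So by the triangle inequality,
$$\|P^j_x-P^j_y\|_1\leq2\,\E\Big[\big\|P^j_{W_1}-P^{j+1}_{W_0}\big\|_1\ \Big|\ e,W_0\Big].$$
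Let $p(x)=P^j_x$ for $x\in V$, and let $p(x)$ be the point mass at $x$ otherwise. Then $p\in\cK_n$ and
$$\sum_{xy\in E(G)}c(xy)\,\|p(x)-p(y)\|_1\leq2\sqrt{2\alpha(1+\log\Delta)} .$$
The radius $n$ does not depend on $c$, and $\alpha$ was arbitrary.
\end{proof}

\section{Weighted amenability implies Property A}\label{s6}
\noindent
We now remove the weight. The argument is the separation argument of \cite[Section 6]{Elek}, applied to maps in $\cK_R$ instead of separators.

\begin{proposition}\label{dual}
Let $G$ be an $(\eps,R)$-weighted amenable graph of bounded vertex degrees. Then some $p\in\cK_R$ satisfies $\|p(x)-p(y)\|_1\leq\eps$ for all edges $xy$.
\end{proposition}
\begin{proof}
The set $\cK_R$ is a product of finite dimensional simplices, so it is compact and convex. By compactness it is enough to treat a finite set $F$ of edges. Let $\mathcal C$ be the set of those $t\in\R^F$ for which some $p\in\cK_R$ satisfies
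$$t_{xy}\geq\|p(x)-p(y)\|_1\quad\text{for all }xy\in F.$$
The set $\mathcal C$ is closed and convex, and increasing a coordinate never leads out of it. We must show that it contains the constant vector $\underline\eps$.

Suppose it does not. By the Hahn--Banach theorem, there is $c\in\R^F$ with
$$\langle c,\underline\eps\rangle<\langle c,t\rangle\quad\text{for all }t\in\mathcal C.$$
Clearly $c\neq0$. Also $c\geq0$, since otherwise the right hand side would be unbounded below. So we may normalize $c$ to be a probability measure on $F$. Then
$$\sum_{xy\in F}c(xy)\,\|p(x)-p(y)\|_1>\eps\quad\text{for all }p\in\cK_R,$$
which contradicts $(\eps,R)$-weighted amenability.
\end{proof}
\noindent
Corollary \ref{cor1} and Propositions \ref{entropy} and \ref{dual} together prove Theorem \ref{main}. \qed
\vi
The radius $R$ obtained in this way is doubly exponential in a power of $1/\eps$. The method does not show that the asymptotic dimension is finite.

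\section{Group actions}\label{s7}
\noindent
A metric space $Z$ has \textbf{bounded geometry} if there are a subset $N\subset Z$ and $r_0\geq0$ such that
\begin{itemize}
\item every point of $Z$ is within distance $r_0$ of $N$,
\item for every $r$, the numbers $|N\cap B(z,r)|$, $z\in Z$, are bounded.
\end{itemize}

\begin{lemma}\label{bg}
An injective space of bounded geometry is thin.
\end{lemma}
\begin{proof}
Let $\gamma=2r_0+1$, and suppose that $Z$ contains the cube $[0,\gamma]^m$. Its $2^m$ corners are at mutual distance $\gamma$. Moving each of them by at most $r_0$, we obtain $2^m$ distinct points of $N$ in a ball of radius $\gamma+r_0$. So $m$ is bounded. Now divide the metric by $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Let $G$ be a Helly graph of bounded vertex degrees. Its injective hull $Z$ is the set of functions $g:V(G)\to[0,\infty)$ satisfying
$$g(x)=\sup_y\big(d_G(x,y)-g(y)\big)\quad\text{for all }x,$$
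with the supremum metric. The space $Z$ is injective, the map $x\mapsto d_G(x,\cdot)$ embeds $G$ isometrically, and the distance from $g$ to the image of $x$ is $g(x)$; see \cite[Section 3]{Lang}.

As in \cite{CCGHO}, the image of $G$ is coarsely dense. Indeed, for $g\in Z$ the balls $B_{\lceil g(y)\rceil}(y,G)$ intersect pairwise, so they have a common vertex $x$. Then $g(x)=\sup_y(d_G(x,y)-g(y))\leq1$. Hence $Z$ has bounded geometry, and $G$ has Property A by Lemma \ref{bg} and Theorem \ref{main}. A Helly group is quasi-isometric to such a graph, so it is exact.

Now let $\Gamma$ act metrically properly and coboundedly on an injective space $Z$. Taking $N$ to be an orbit, we see that $Z$ has bounded geometry. Injective spaces are geodesic \cite{Lang}. So by the \v Svarc--Milnor lemma, $\Gamma$ is finitely generated and its Cayley graph is quasi-isometric to $Z$. Lemma \ref{bg} and Theorem \ref{main} show that $\Gamma$ is exact.
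\end{proof}
\noindent
Combining Theorem \ref{groups} with \cite{CCGHO,HuO}, and with the fact that Property A passes to coarsely embedded spaces, we obtain the following.

\begin{corollary}
The following groups are exact:
\begin{itemize}
\item weak Garside groups of finite type, and in particular Garside groups of finite type,
\item finitely presented graphical $C(4)$--$T(4)$ small cancellation groups,
\item finitely generated groups acting properly, not necessarily cocompactly, on a Helly graph of bounded vertex degrees.
\end{itemize}
\end{corollary}
\noindent
Through \cite{HHP}, Theorem \ref{groups} also gives another proof that hierarchically hyperbolic groups are exact.

\section{Systolic graphs}\label{s8}
\noindent
In this section we prove Theorem \ref{syst}. Let $G$ be the $1$-skeleton of a systolic complex, with degrees at most $\Delta$. Fix a vertex $o$, write $|x|=d_G(o,x)$, and let $S_n$ be the graph induced on the sphere of radius $n$ around $o$. For $v\in S_{n+1}$, let $\sigma_v$ be the set of neighbours of $v$ in $S_n$. We use the following standard facts \cite{JS,Chepoi2}:
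\begin{itemize}
\item $G$ has no induced cycle of length $4$ or $5$,
\item each $\sigma_v$ is a non-empty clique,
\item if $u,v\in S_{n+1}$ are adjacent, then $\sigma_u\cap\sigma_v\neq\emptyset$.
\end{itemize}
We order the spheres linearly, one after the other. Once $S_n$ is ordered, put $f(v)=\min\sigma_v$ for $v\in S_{n+1}$, and order $S_{n+1}$ so that $u\leq v$ implies $f(u)\leq f(v)$. The next lemma is due to Chepoi \cite{Chepoi1}; we include its proof.

\begin{lemma}\label{bfs}
If $u<v$ are adjacent vertices of $S_{n+1}$, then $f(v)\in\sigma_u$.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $a=f(u)$ and $b=f(v)$, and suppose that $b\notin\sigma_u$. Then $a<b$, so $a\notin\sigma_v$. Take $c\in\sigma_u\cap\sigma_v$. Both $a$ and $b$ are adjacent to $c$ and smaller than $c$. By induction, both are adjacent to $f(c)$. If $a$ and $b$ are adjacent, then $u,a,b,v$ is an induced $4$-cycle. Otherwise $u,a,f(c),b,v$ is an induced $5$-cycle. Both are impossible.
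\end{proof}
\noindent
Write $x\simeq y$ if $x$ and $y$ are equal or adjacent. A \textbf{walk} is a sequence of vertices in which consecutive terms are related by $\simeq$. Lemma \ref{bfs} has two consequences for $x,y,z\in S_{n+1}$:
\begin{itemize}
\item[(a)] if $x\simeq y$, then $f(x)\simeq f(y)$,
\item[(b)] if $x\simeq y$, $x\simeq z$, $x\leq y$ and $x\leq z$, then $f(y)\simeq f(z)$.
\end{itemize}
In both cases, the two images lie in the clique $\sigma_w$, where $w$ is the smallest of the vertices involved.

\begin{lemma}\label{valley}
Let $x_0,\dots,x_m$ be a walk in $S_n$, where $n\geq m$. If $x_t\leq x_0$ and $x_t\leq x_m$ for all $0<t<m$, then $f^m(x_0)\simeq f^m(x_m)$.
\end{lemma}
\begin{proof}
For $m\leq1$ this follows from (a). For $m\geq2$, choose $0<t<m$ with $x_t$ minimal. By (b), $f(x_{t-1})\simeq f(x_{t+1})$. Applying $f$ and omitting the term with index $t$, we get a walk of length $m-1$ in $S_{n-1}$ that satisfies the same hypothesis. Now use induction.
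\end{proof}

\begin{proposition}\label{collapse}
For every integer $L\geq2$ there is a map $\Phi:V(G)\to V(G)$ such that, for all $x$,
$$d_G(x,\Phi(x))\leq8L\quad\text{and}\quad|\Phi(B_L(x,G))|\leq3(\Delta+1)(2L+1)+1 .$$
\end{proposition}
\begin{proof}
For $|y|\geq n$ let $\pi_n(y)=f^{|y|-n}(y)\in S_n$. By (a), and since the sets $\sigma_v$ are cliques, $\pi_n$ preserves the relation $\simeq$.

Put $n(y)=L\lfloor|y|/L\rfloor-2L$. If $n(y)<4L$, then $|y|<7L$, and we set $\Phi(y)=o$. Otherwise let $n=n(y)$, and let $m(y)$ be the largest vertex that can be reached from $\pi_n(y)$ by a walk of length at most $L$ in $S_n$. We set $\Phi(y)=f^{4L}(m(y))$. Since $|y|-n<3L$, the first inequality holds.

The function $n(\cdot)$ takes at most three values on $B_L(x,G)$. Fix such a value $n\geq4L$, and let $U$ be the set of vertices of the ball where it is taken. We have $n\leq|x|-L$, so $\pi_n$ is defined on the whole ball. Hence for each $y\in U$ there is a walk of length at most $L$ in $S_n$ from $\pi_n(y)$ to $\pi_n(x)$.

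Choose $y_1\in U$ with $m(y_1)$ maximal, and a walk $T$ of length at most $2L$ in $S_n$ from $\pi_n(x)$ to $m(y_1)$. Let $y\in U$ satisfy $m(y)<m(y_1)$. Walk in $S_n$ from $m(y)$ to $\pi_n(y)$ and then to $\pi_n(x)$, using at most $L$ steps for each part. By the definition of $m(y)$, no vertex larger than $m(y)$ is visited. Continue along $T$ up to the first vertex $w>m(y)$. The resulting walk has length at most $4L$ and satisfies the hypothesis of Lemma \ref{valley}. Together with (a), this gives $\Phi(y)\simeq f^{4L}(w)$.

Thus every vertex of $\Phi(U)$ is equal or adjacent to a vertex of $f^{4L}(T)$. So $|\Phi(U)|\leq(\Delta+1)(2L+1)$, and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{syst}]
We finish with the averaging argument of \cite{SW}. Let $A_r(x)=\Phi(B_r(x,G))$, and let $u_r(x)$ be the uniform measure on $A_r(x)$. If $x$ and $y$ are adjacent and $r\geq1$, then both $A_r(x)$ and $A_r(y)$ lie between $A_{r-1}(x)$ and $A_{r+1}(x)$. Therefore
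$$\|u_r(x)-u_r(y)\|_1\leq2\Big(1-\frac{|A_{r-1}(x)|}{|A_{r+1}(x)|}\Big)\leq2\log\frac{|A_{r+1}(x)|}{|A_{r-1}(x)|}.$$
Set $p(x)=\frac1{L-1}\sum_{r=1}^{L-1}u_r(x)$. Then $p\in\cK_{9L}$, and summing the inequality above gives
$$\|p(x)-p(y)\|_1\leq\frac{4\log|A_L(x)|}{L-1}.$$
By Proposition \ref{collapse}, this tends to $0$ uniformly in $x$ as $L\to\infty$. So $G$ has Property A. A systolic group acts properly and cocompactly on such a graph, hence it is exact.
\end{proof}

\end{document}
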